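\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem*{THM}{Main Theorem}
\newtheorem*{COR}{Main Corollary}
\newtheorem*{THMA}{Theorem A}
\newtheorem*{THMB}{Theorem B}
\newtheorem*{THMC}{Theorem C}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dom}{\mathrm{dom}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\Lim}{\mathrm{lim}}
\newcommand{\bb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\A}{\mathbf{A}}
\newcommand{\cH}{\check{\mathrm{H}}}

\title[Vanishing derived limits and the continuum]{Simultaneously vanishing higher derived limits and the size of the continuum}
\author{Claude}
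\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bergfalk, Hru\v{s}\'{a}k, and Lambie-Hanson proved that adding $\beth_\omega$-many Cohen reals makes all higher derived limits of the Marde\v{s}i\'{c}--Prasolov system $\A$ vanish, and asked how small the continuum can be when these limits vanish. We prove that $\aleph_{n+1}$-many Cohen reals suffice for the degrees $1,\dots,n$, so that $\aleph_\omega$-many suffice for all degrees. We also prove in \textsf{ZFC} that vanishing in the degrees $1,\dots,n$ implies $\mathfrak{d}\geq\aleph_{n+1}$. Both bounds are therefore sharp, and the least value of the continuum compatible with $\Lim^n\A=0$ for all $n>0$ is exactly $\aleph_{\omega+1}$. The lower bound comes from showing that simultaneous vanishing with integer coefficients implies simultaneous vanishing with arbitrary coefficients. Finally, after adding a strongly compact number of Cohen reals, the higher limits of the wider systems $\A_\kappa$ vanish for every $\kappa$.
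\end{abstract}

\subjclass[2020]{03E35, 03E17, 03E75, 18G10, 55N07}

\keywords{Cohen forcing, derived limit, dominating number, strong homology}

\maketitle

\section{Introduction}

In studying the additivity of strong homology, Marde\v{s}i\'{c} and Prasolov \cite{mp} were led to an inverse system $\A$ of abelian groups indexed by ${}^\omega\omega$, and to the question of whether its higher derived limits vanish. We write $\A_\kappa[H]$ for the version of this system indexed by ${}^\kappa\omega$ with coefficients in an abelian group $H$, omitting $\kappa$ when it is $\omega$ and $H$ when it is $\bb{Z}$. The subsequent work most relevant to this paper runs in two directions.
\begin{enumerate}
\item \emph{Vanishing.} We have $\Lim^1\A=0$ under the Proper Forcing Axiom \cite{dsv}, and also after adding $\aleph_2$-many Cohen reals \cite{kamo}. Bergfalk and Lambie-Hanson \cite{bl} obtained a model of ``$\Lim^n\A=0$ for all $n>0$'' from a weakly compact cardinal. Bergfalk, Hru\v{s}\'{a}k, and Lambie-Hanson \cite{bhl} then proved that this statement holds after adding $\beth_\omega$-many Cohen reals, so that it is consistent with $2^{\aleph_0}=\aleph_{\omega+1}$. Bannister \cite{ban1} extended their theorem to a class of systems containing each $\A_\kappa[H]$, using $\beth_\omega(\kappa)$-many Cohen reals.
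\item \emph{Nonvanishing.} The continuum hypothesis implies $\Lim^1\A\neq 0$ \cite{mp}. Casarosa and Lambie-Hanson \cite{cl} proved that $\mathfrak{d}=\aleph_n$ implies $\Lim^n\A[H]\neq 0$ for $H$ free of rank $\aleph_n$. For $H=\bb{Z}$ and $n>1$, the corresponding results assume a guessing principle such as a diamond, a weak diamond, or $\clubsuit$ \cite{berg,vv,cl,ban3,cas}.
\end{enumerate}
These works place the least value of the continuum compatible with ``$\Lim^n\A=0$ for all $n>0$'' somewhere between $\aleph_2$ and $\aleph_{\omega+1}$. The problem of determining it is posed in \cite{bl,bhl,cl,ban2}. Our main result reduces the number of Cohen reals needed in \cite{bhl} and proves a matching lower bound.

\begin{THM}
Let $n$ be a positive integer.
\begin{enumerate}
\item If $\chi\geq\aleph_{n+1}$, then $\Add(\omega,\chi)$ forces that $\Lim^k\A_\kappa[H]=0$ for all $1\leq k\leq n$, all infinite $\kappa\leq\chi$, and all abelian groups $H$.
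\item If $\Lim^k\A=0$ for all $1\leq k\leq n$, then $\mathfrak{d}\geq\aleph_{n+1}$.
\end{enumerate}
In particular, the statement ``$\Lim^k\A=0$ for all $k>0$'' holds after adding $\aleph_\omega$-many Cohen reals to any model of \textsf{ZFC}, and it implies $\mathfrak{d}\geq\aleph_{\omega+1}$.
\end{THM}

For comparison, even over a model of \textsf{GCH}, the argument of \cite{bhl} uses $\aleph_{n^2+2n-1}$-many Cohen reals in degree $n$.

\begin{COR}
The least value of $2^{\aleph_0}$ compatible with ``$\Lim^k\A=0$ for all $1\leq k\leq n$'' is $\aleph_{n+1}$, and the least value compatible with ``$\Lim^k\A=0$ for all $k>0$'' is $\aleph_{\omega+1}$. Over a model of \textsf{CH}, the poset $\Add(\omega,\chi)$ forces the first statement if and only if $\chi\geq\aleph_{n+1}$, and the second if and only if $\chi\geq\aleph_\omega$.
\end{COR}

This settles Questions 7.1, 7.2, and 7.3 of \cite{bhl}. Part (2) of the Main Theorem comes from combining the result of \cite{cl} quoted above with the following theorem of \textsf{ZFC}. Its last sentence answers a question of Bannister \cite[\S 4]{ban2}, who noted that a positive answer would make $\aleph_{\omega+1}$ optimal.

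\begin{THMA}
Suppose that $\Lim^k\A=0$ for all $1\leq k\leq n$. Then $\Lim^k\A[H]=0$ for every abelian group $H$ and all $1\leq k<n$, and $\Lim^n\A[H]=0$ for every free abelian group $H$. In particular, if $\Lim^k\A=0$ for all $k>0$, then $\Lim^k\A[H]=0$ for all $k>0$ and all $H$.
\end{THMA}

When $\mathfrak{d}=\aleph_n$, the Main Theorem gives a nonzero limit in \emph{some} degree $k\leq n$. For $n\geq 3$, one cannot insist that $k=n$:

\begin{THMB}
Martin's Axiom implies that $\Lim^n\A=0$ for all $n\geq 3$.
\end{THMB}

Our last theorem removes the restriction $\kappa\leq\chi$ from the Main Theorem, at the price of a large cardinal. Whether its conclusion is consistent is asked in \cite[\S 4]{ban2}; by \cite{bc}, that conclusion fails in $L$.

\begin{THMC}
If $\chi$ is strongly compact, then $\Add(\omega,\chi)$ forces that $\Lim^n\A_\kappa[H]=0$ for all $n>0$, all infinite cardinals $\kappa$, and all abelian groups $H$.
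\end{THMC}

The proof of part (1) of the Main Theorem keeps the two-step plan of \cite{bhl}: a cocycle is first trivialized on a small set of Cohen reals, and its triviality is then propagated to the whole index set. The second step is taken from \cite{bhl} and its reformulation in \cite{ban1}. The saving occurs in the first step, where we use no $\Delta$-systems or partition relations. Instead, we take a single Cohen real which is generic over the restricted cocycle and alter its values one at a time. This costs one cardinal per degree.

Theorem A rests on a self-similarity of $\A$. Replace each point of $\omega\times\omega$ by an infinite line. The resulting three-dimensional system is again a copy of $\A$, and computing its limits one direction at a time produces those of $\A[\bb{Z}^\omega]$. Short exact sequences then lead from $\bb{Z}^\omega$ to all other groups. Reindexings and exact sequences are used in a related way in \cite{ban2} to treat towers of finitely generated groups.

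In Section \ref{prelim} we describe the derived limits as \v{C}ech cohomology groups. Section \ref{propagating} contains a lemma on double complexes which serves for both bounds. Part (1) of the Main Theorem is proved in Section \ref{defining}. Theorem A, part (2), and the Main Corollary are proved in Section \ref{coefficients}. Sections \ref{martin} and \ref{width} contain the proofs of Theorems B and C, and Section \ref{conclusion} lists what remains open.

\section{Preliminaries}\label{prelim}

\subsection{Notational conventions}
For an abelian group $H$ and a set $X$, we write $H^X$ for the group of all functions from $X$ to $H$, and $H^{(X)}$ for the subgroup of finitely supported functions. Sums of functions are taken on the intersection of their domains. If $\vec{s}=(s_0,\dots,s_n)$ is a tuple, then $\vec{s}^{\,i}$ is the result of deleting $s_i$. The cohomology groups of a cochain complex $E$ are written $\mc{H}^n(E)$.

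The \emph{columns} of $Z\times\omega$ are the sets $\{\xi\}\times\omega$ for $\xi\in Z$. A subset of $Z\times\omega$ is \emph{column-finite} if it meets each column in a finite set. For $f:Z\to\omega$, let $I(f)=\{(\xi,k)\mid k\leq f(\xi)\}$. For an infinite cardinal $\kappa$, the system $\A_\kappa[H]$ is indexed by ${}^\kappa\omega$, ordered pointwise. Its terms are the groups $H^{(I(f))}$ and its bonding maps are the restrictions.

For a set $\Gamma$, let $\bb{P}_\Gamma$ be the poset of finite partial functions from $\Gamma$ to $\omega$, ordered by reverse inclusion. If $|\Gamma|=\chi$ is infinite, this is $\Add(\omega,\chi)$. A \emph{Cohen extension} is a generic extension by some $\bb{P}_\Gamma$, with $\Gamma$ possibly empty. We identify a finitely supported function with its restriction to its support when we speak of a condition deciding it.

\subsection{Derived limits as \v{C}ech cohomology}

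\begin{definition}
Let $\mc{X}=\langle X_s\mid s\in S\rangle$ be a family of sets, and for $\vec{s}\in S^{n+1}$ let $X_{\vec{s}}=\bigcap_{i\leq n}X_{s_i}$. The group $C^n(\mc{X};H)$ consists of all
\[
c\in\prod_{\vec{s}\in S^{n+1}}H^{(X_{\vec{s}})}
\]
which are \emph{alternating}: $c$ vanishes on tuples with a repeated entry, and permuting a tuple multiplies the value of $c$ by the sign of the permutation. The differential is $dc(\vec{s})=\sum_i(-1)^ic(\vec{s}^{\,i})$, and the cohomology groups are denoted $\cH^n(\mc{X};H)$.
\end{definition}

Given a linear order of $S$, an alternating cochain is freely determined by its values on strictly increasing tuples. The group $\cH^0(\mc{X};H)$ consists of the functions $\bigcup\mc{X}\to H$ which are finitely supported on each $X_s$. We write $\mc{X}\cap Y$ for $\langle X_s\cap Y\mid s\in S\rangle$. We say that $\mc{Y}$ \emph{refines} $\mc{X}$ if each member of $\mc{Y}$ is contained in a member of $\mc{X}$. Three elementary facts will be used repeatedly.
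\begin{enumerate}
\item[(F1)] Families which refine each other have isomorphic cohomology. This is the usual invariance of \v{C}ech cohomology under mutual refinement.
\item[(F2)] If some $X_s$ contains all members of $\mc{X}$, then $\cH^0(\mc{X};H)=H^{(X_s)}$ and $\cH^n(\mc{X};H)=0$ for $n>0$. A contraction is given by $c\mapsto c(s,\,\cdot\,)$.
\item[(F3)] $\cH^n(\mc{X}\cap Y;H)$ is a direct summand of $\cH^n(\mc{X};H)$. Indeed, every cochain splits into its parts on $Y$ and off $Y$, and $d$ respects this splitting.
\end{enumerate}

Let $\mc{I}_\kappa$ be the family of all column-finite subsets of $\kappa\times\omega$, indexed by itself. The first isomorphism below is standard (see \cite[\S 2.3]{bhl} and \cite[\S 3]{ban1}), and the second is an instance of (F1).

\begin{fact}\label{cech}
For all $n\geq 0$,
\[
\Lim^n\A_\kappa[H]\cong\cH^n(\langle I(f)\mid f\in{}^\kappa\omega\rangle;H)\cong\cH^n(\mc{I}_\kappa;H).
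\]
\end{fact}

A function on $\kappa\times\omega$ is finitely supported on every column-finite set exactly when its support lies in finitely many columns. Hence
\begin{equation}\label{degreezero}
\cH^0(\mc{I}_\kappa;H)=\textstyle\bigoplus_\kappa H^\omega.
\end{equation}

\subsection{Exact sequences of coefficients}

\begin{lemma}\label{les}
A short exact sequence $0\to H'\to H\to H''\to 0$ induces an exact sequence
\[
0\to\Lim^1\A_\kappa[H']\to\Lim^1\A_\kappa[H]\to\Lim^1\A_\kappa[H'']\to\Lim^2\A_\kappa[H']\to\cdots.
\]
Consequently, if $\Lim^k\A_\kappa[H]=0$ for all $1\leq k\leq n$ and all divisible $H$, then the same holds for all $H$.
\end{lemma}

\begin{proof}
The complex $C^\bullet(\mc{I}_\kappa;H)$ is an exact functor of $H$, so there is a long exact cohomology sequence. Its first connecting map is zero, because the right side of (\ref{degreezero}) is also exact in $H$. For the second assertion, embed the given group in a divisible group and note that the quotient is divisible.
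\end{proof}

Every divisible group is a direct summand of $(\bb{Q}\oplus\bb{Q}/\bb{Z})^{(\lambda)}$ for some cardinal $\lambda$. Thus, to prove vanishing in the degrees $1,\dots,n$ for all coefficient groups in a forcing extension, \emph{it suffices to treat divisible groups from the ground model}.

\section{Propagating trivializations}\label{propagating}

We begin with a standard consequence of the spectral sequence of a double complex.

\begin{lemma}\label{edge}
Let $n\geq 1$, and let $D=(D^{p,q})_{p,q\geq 0}$ be a double complex with commuting differentials $\delta:D^{p,q}\to D^{p+1,q}$ and $d:D^{p,q}\to D^{p,q+1}$. Define complexes $C$ and $E$ by
\[
C^q=\ker(\delta:D^{0,q}\to D^{1,q}),\qquad E^p=\ker(d:D^{p,0}\to D^{p,1}).
\]
Suppose that
\begin{enumerate}
\item[(a)] each row $D^{\bullet,q}$ is exact in all positive degrees, and
\item[(b)] each column $D^{p,\bullet}$ is exact in the degrees $1,\dots,n-1$.
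\end{enumerate}
Then there is an exact sequence, natural in $D$,
\[
0\to\mc{H}^n(E)\to\mc{H}^n(C)\to\mc{H}^n(D^{0,\bullet}),
\]
whose last map is induced by inclusion.
\end{lemma}

\begin{proof}
By (a), the inclusion of $C$ into the total complex $\Tot(D)$ is an isomorphism on cohomology. Filter $\Tot(D)$ by $p$. The resulting spectral sequence \cite[\S 5.6]{weibel} has $E_2^{p,0}=\mc{H}^p(E)$, and by (b) it has $E_2^{p,q}=0$ for $1\leq q<n$. Any differential into position $(n,0)$ on the second or a later page starts in one of these vanishing rows, so $E_\infty^{n,0}=\mc{H}^n(E)$. Also, $E_\infty^{p,n-p}=0$ for $0<p<n$. Therefore $\mc{H}^n(E)$ is identified with the first filtration subgroup of $\mc{H}^n(\Tot(D))$, which is the kernel of the map to $\mc{H}^n(D^{0,\bullet})$.
\end{proof}

Part (2) of the next lemma is a form of the propagation argument of \cite[\S 4]{bhl} and \cite[\S 4]{ban1}. Part (1) will be used for the lower bound.

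\begin{lemma}\label{propagation}
Let $n\geq 1$. Suppose that $\mc{Y}=\langle Y_t\mid t\in T\rangle$ refines $\mc{X}=\langle X_s\mid s\in S\rangle$, and that $\cH^q(\mc{Y}\cap X_{\vec{s}};H)=0$ for all $1\leq q<n$ and all nonempty tuples $\vec{s}$. Let $E$ be the complex of alternating cochains on $S$ whose value at each $\vec{s}$ lies in $\cH^0(\mc{Y}\cap X_{\vec{s}};H)$.
\begin{enumerate}
\item $\mc{H}^n(E)$ embeds into $\cH^n(\mc{Y};H)$.
\item Suppose also that $\mc{Y}$ is a subfamily of $\mc{X}$ and that $\cH^0(\mc{Y}\cap X_{\vec{s}};H)=H^{(X_{\vec{s}})}$ for all $\vec{s}$. Then the restriction map $\cH^n(\mc{X};H)\to\cH^n(\mc{Y};H)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D=D(\mc{X},\mc{Y})$ be the double complex in which $D^{p,q}$ consists of the elements of
\[
\prod_{\vec{s}\in S^{p+1}}\ \prod_{\vec{t}\in T^{q+1}}H^{(X_{\vec{s}}\cap Y_{\vec{t}})}
\]
that are alternating in $\vec{s}$ and in $\vec{t}$ separately, with the two \v{C}ech differentials. Each row is a product of complexes $C^\bullet(\mc{X}\cap Y_{\vec{t}};H)$. Since $\mc{Y}$ refines $\mc{X}$, (F2) applies to these complexes. So condition (a) of Lemma \ref{edge} holds, and $C=C^\bullet(\mc{Y};H)$. Each column is a product of complexes $C^\bullet(\mc{Y}\cap X_{\vec{s}};H)$. So condition (b) holds, and the complex $E$ of Lemma \ref{edge} is the one defined above. This proves (1).

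In the situation of (2) we have $E=C^\bullet(\mc{X};H)$. Restricting the variable $\vec{s}$ to tuples from $T$ gives a morphism $D(\mc{X},\mc{Y})\to D(\mc{Y},\mc{Y})$, whose target satisfies (a) and (b) by (F2). This morphism is the identity on $C$, and on $E$ it is the restriction map $C^\bullet(\mc{X};H)\to C^\bullet(\mc{Y};H)$. By naturality, the embedding in (1) factors through the restriction map on cohomology. That map is therefore injective.
\end{proof}

\section{Defining trivializations}\label{defining}

Throughout this section we fix, in $V$, a positive integer $n$, an abelian group $H$, a nonempty set $Z$, and a set $\Gamma\supseteq\omega_{n+1}\times Z$. Let $G$ be $\bb{P}_\Gamma$-generic over $V$, and let $F=\bigcup G$. For $\alpha<\omega_{n+1}$, define $f_\alpha:Z\to\omega$ by $f_\alpha(\xi)=F(\alpha,\xi)$. Write $I(\vec{\alpha})$ for $\bigcap_iI(f_{\alpha_i})$, and let
\[
\mc{C}_m=\langle I(f_\alpha)\mid\alpha<\omega_m\rangle\qquad(1\leq m\leq n+1).
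\]
After renaming coordinates, what follows applies whenever $V$ contains an injection of $\omega_{n+1}\times Z$ into $\Gamma$.

\begin{theorem}\label{cohen}
In $V[G]$, if $\mc{X}$ is a family of column-finite subsets of $Z\times\omega$ and $\mc{C}_{n+1}$ refines $\mc{X}$, then $\cH^n(\mc{X};H)=0$.
\end{theorem}

The proof uses two lemmas. The first concerns degree $0$.

\begin{lemma}\label{tall}
In $V[G]$, the family $\mc{C}_1$ covers $Z\times\omega$, and every infinite column-finite $X\subseteq Z\times\omega$ has infinite intersection with a member of $\mc{C}_1$. Hence $\cH^0(\mc{C}_m\cap X;H)=H^{(X)}$ for every column-finite $X$ and every $1\leq m\leq n+1$.
\end{lemma}

\begin{proof}
That $\mc{C}_1$ covers $Z\times\omega$ is immediate from genericity. For the second assertion we may assume that $X$ is countable. By the countable chain condition, $X\in V[G\cap\bb{P}_B]$ for some countable $B\subseteq\Gamma$ in $V$. Choose $\alpha<\omega_1$ with $(\{\alpha\}\times Z)\cap B=\emptyset$. Then $f_\alpha$ is generic over $V[G\cap\bb{P}_B]$. Since $X$ meets infinitely many columns, $X\cap I(f_\alpha)$ is infinite. The last assertion follows by applying this to the support of an element of $\cH^0(\mc{C}_m\cap X;H)$.
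\end{proof}

The second lemma takes the place of the $\Delta$-system analysis in \cite[\S\S 5--6]{bhl}.

\begin{lemma}\label{key}
In $V[G]$, the restriction map $\cH^n(\mc{C}_{n+1};H)\to\cH^n(\mc{C}_n;H)$ is zero.
\end{lemma}

\begin{proof}
Let $c\in C^n(\mc{C}_{n+1};H)$ be a cocycle. Fix a name $\dot{c}$ for $c$ and a condition $p\in G$ forcing that $\dot{c}$ is such a cocycle. Working in $V$, choose for each $\vec{\alpha}\in(\omega_n)^{n+1}$ a maximal antichain below $p$ of conditions deciding $\dot{c}(\vec{\alpha})$. Let $B\subseteq\Gamma$ be the union of the domains of all these conditions; note that $\dom(p)\subseteq B$. The antichains are countable, so $|B|\leq\aleph_n$. We may therefore fix $\gamma\in\omega_{n+1}\setminus\omega_n$ with $(\{\gamma\}\times Z)\cap B=\emptyset$.

Now work in $V[G]$. For $x=(\xi,k)\in Z\times\omega$, let $F_x$ agree with $F$ except that $F_x(\gamma,\xi)=k$, and let $G_x$ be the set of finite subfunctions of $F_x$. This is the image of $G$ under an automorphism of $\bb{P}_\Gamma$ lying in $V$, so it is generic over $V$. Let $c_x$ be the interpretation of $\dot{c}$ by $G_x$. The filters $G$ and $G_x$ contain the same conditions with domain contained in $B$. Therefore:
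\begin{itemize}
\item $p\in G_x$, so $c_x$ is a cocycle for the version of $\mc{C}_{n+1}$ read off from $F_x$;
\item $c_x(\vec{\alpha})=c(\vec{\alpha})$ for all $\vec{\alpha}\in(\omega_n)^{n+1}$.
\end{itemize}
The version of $\mc{C}_{n+1}$ read off from $F_x$ differs from the original at most in its $\gamma^{\mathrm{th}}$ member, and that member now contains $x$. We may thus define
\[
b(\vec{\beta})(x)=c_x(\gamma,\vec{\beta})(x)\qquad\text{for }\vec{\beta}\in(\omega_n)^n\text{ and }x\in I(\vec{\beta}).
\]
The family $b$ belongs to $V[G]$ and is alternating. Let $\vec{\alpha}\in(\omega_n)^{n+1}$ and $x\in I(\vec{\alpha})$. Evaluating the identity $dc_x(\gamma,\vec{\alpha})=0$ at $x$ gives
\[
c(\vec{\alpha})(x)=c_x(\vec{\alpha})(x)=\sum_{i=0}^n(-1)^ic_x(\gamma,\vec{\alpha}^{\,i})(x)=\sum_{i=0}^n(-1)^ib(\vec{\alpha}^{\,i})(x).
\]

It remains to check that each $b(\vec{\beta})$ is finitely supported. Choose $q\in G$ below $p$ deciding $\dot{c}(\gamma,\vec{\beta})$. If $x=(\xi,k)$ and $(\gamma,\xi)\notin\dom(q)$, then $q\in G_x$, so $c_x(\gamma,\vec{\beta})$ and $c(\gamma,\vec{\beta})$ have the same support. Hence, outside of finitely many columns, the support of $b(\vec{\beta})$ is contained in the finite support of $c(\gamma,\vec{\beta})$. Since $I(\vec{\beta})$ is column-finite, the exceptional columns contribute only finitely many more points. Thus $b\in C^{n-1}(\mc{C}_n;H)$, and $db$ is the restriction of $c$.
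\end{proof}

\begin{proof}[Proof of Theorem \ref{cohen}]
We argue by induction on $n$. By (F1), we may adjoin $\mc{C}_{n+1}$ to $\mc{X}$ and so assume that it is a subfamily of $\mc{X}$. If $1\leq q<n$, then $\mc{C}_{q+1}$ is a subfamily of $\mc{C}_n$, so $\cH^q(\mc{C}_n;H)=0$ by the inductive hypothesis. By (F3) and Lemma \ref{tall}, the hypotheses of Lemma \ref{propagation}(2) hold with $\mc{Y}=\mc{C}_n$. The composite of restriction maps
\[
\cH^n(\mc{X};H)\to\cH^n(\mc{C}_{n+1};H)\to\cH^n(\mc{C}_n;H)
\]
is therefore injective. By Lemma \ref{key}, it is also zero.
\end{proof}

\begin{proof}[Proof of part (1) of the Main Theorem]
If $\chi\geq\aleph_{n+1}$ and $\kappa\leq\chi$, then $\Add(\omega,\chi)$ is isomorphic to $\bb{P}_\Gamma$ for some $\Gamma\supseteq\omega_{n+1}\times\kappa$. For $H\in V$, apply Theorem \ref{cohen} in each degree $k\leq n$, with $Z=\kappa$ and $\mc{X}=\mc{I}_\kappa$. By the remark following Lemma \ref{les}, this suffices for all $H$ in the extension.
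\end{proof}

\section{Enlarging the coefficients}\label{coefficients}

The arguments of this section take place in \textsf{ZFC}. The main point is the following.

\begin{proposition}\label{power}
Let $n\geq 1$, and suppose that $\Lim^q\A[H]=0$ for all $1\leq q<n$. Then $\Lim^n\A[H^\omega]$ embeds into $\Lim^n\A[H]$.
\end{proposition}

\begin{proof}
We define two families of subsets of $\omega\times\omega\times\omega$. Let $\mc{Y}$ consist of all sets having finite intersection with each plane $\{j\}\times\omega\times\omega$, and let
\[
\mc{X}=\langle I(f)\times\omega\mid f\in{}^\omega\omega\rangle.
\]
Then $\mc{Y}$ refines $\mc{X}$. A bijection of $\omega\times\omega$ with $\omega$, applied to the last two coordinates, carries $\mc{Y}$ onto $\mc{I}_\omega$. Hence
\[
\cH^n(\mc{Y};H)\cong\Lim^n\A[H].
\]

Fix a nonempty tuple $\vec{f}$ from ${}^\omega\omega$, and let $g$ be its pointwise minimum, so that $X_{\vec{f}}=I(g)\times\omega$. Each plane $\{j\}\times\omega\times\omega$ meets $X_{\vec{f}}$ in finitely many of the lines $\{x\}\times\omega$ with $x\in I(g)$. The members of $\mc{Y}\cap X_{\vec{f}}$ are therefore exactly the subsets of $I(g)\times\omega$ having finite intersection with each of these lines. Since $I(g)$ is countably infinite, $\mc{Y}\cap X_{\vec{f}}$ is, up to repetitions, another copy of $\mc{I}_\omega$. It follows that
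\[
\cH^q(\mc{Y}\cap X_{\vec{f}};H)\cong\Lim^q\A[H]=0\qquad(1\leq q<n).
\]
Moreover, by (\ref{degreezero}), the group $\cH^0(\mc{Y}\cap X_{\vec{f}};H)$ consists of the functions $I(g)\times\omega\to H$ which are supported on finitely many lines. In other words,
\[
\cH^0(\mc{Y}\cap X_{\vec{f}};H)=(H^\omega)^{(I(g))},
\]
and this identification commutes with restrictions. The complex $E$ of Lemma \ref{propagation} is thus $C^\bullet(\langle I(f)\mid f\in{}^\omega\omega\rangle;H^\omega)$, whose $n^{\mathrm{th}}$ cohomology group is $\Lim^n\A[H^\omega]$. Now apply part (1) of that lemma.
\end{proof}

Call an abelian group $H$ \emph{$n$-null} if $\Lim^k\A[H]=0$ for all $1\leq k\leq n$. Every group is $0$-null, and the $n$-null groups are closed under finite direct sums and direct summands. Proposition \ref{power} and Lemma \ref{les} give the following rules, in which $n\geq 1$ and $0\to H'\to H\to H''\to 0$ is exact.
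\begin{enumerate}
\item[(i)] If $H$ is $n$-null, then so is $H^\omega$.
\item[(ii)] If $H'$ is $n$-null and $H$ is $(n-1)$-null, then $H''$ is $(n-1)$-null.
\item[(iii)] If $H$ is $n$-null and $H''$ is $(n-1)$-null, then $H'$ is $n$-null.
\end{enumerate}

\begin{proof}[Proof of Theorem A]
Suppose that $\bb{Z}$ is $n$-null. By (i), so is $\bb{Z}^\omega$. Apply $\mathrm{Hom}(-,\bb{Z})$ to a free resolution $0\to\bb{Z}^{(\omega)}\to\bb{Z}^{(\omega)}\to\bb{Q}\to 0$. Since $\mathrm{Hom}(\bb{Q},\bb{Z})=0$, we obtain an exact sequence
\[
0\to\bb{Z}^\omega\to\bb{Z}^\omega\to\mathrm{Ext}(\bb{Q},\bb{Z})\to 0.
\]
By (ii), $\mathrm{Ext}(\bb{Q},\bb{Z})$ is $(n-1)$-null. This group is a $\bb{Q}$-vector space. It is nonzero, being the quotient of the uncountable group $\mathrm{Hom}(\bb{Q},\bb{Q}/\bb{Z})$ by $\mathrm{Hom}(\bb{Q},\bb{Q})$. So it has $\bb{Q}$ as a direct summand, and $\bb{Q}$ is $(n-1)$-null. By (ii) again, $\bb{Q}/\bb{Z}$ is $(n-1)$-null. Hence, by (i), so is
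\[
K=(\bb{Q}\oplus\bb{Q}/\bb{Z})^\omega.
\]
The group $K$ is divisible, and it contains $\bb{Q}^\omega$ as well as $(\bb{Z}/p\bb{Z})^\omega$ for every prime $p$. Its torsion-free rank and all of its $p$-ranks are therefore $2^{\aleph_0}$. By the structure theorem for divisible groups, every divisible group of cardinality at most $2^{\aleph_0}$ is a direct summand of $K$, and so is $(n-1)$-null.

A cocycle in $C^k(\mc{I}_\omega;H)$ involves at most $2^{\aleph_0}$ elements of $H$. If $H$ is divisible, these lie in a divisible subgroup of cardinality at most $2^{\aleph_0}$. Thus every divisible group is $(n-1)$-null. By Lemma \ref{les}, every abelian group is $(n-1)$-null.

Finally, let $H$ be free. By the same counting argument, we may assume that its rank is at most $2^{\aleph_0}$. Then $H$ may be regarded as a subgroup of $\bb{Z}^\omega$, which is torsion-free of rank $2^{\aleph_0}$. Since $\bb{Z}^\omega$ is $n$-null and $\bb{Z}^\omega/H$ is $(n-1)$-null, (iii) shows that $H$ is $n$-null.
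\end{proof}

We now invoke the theorem of Casarosa and Lambie-Hanson.

\begin{fact}[{\cite[Theorem A(1)]{cl}}]\label{clfact}
If $1\leq m<\omega$ and $\mathfrak{d}=\aleph_m$, then $\Lim^m\A[\bb{Z}^{(\omega_m)}]\neq 0$.
\end{fact}

\begin{proof}[Proof of part (2) of the Main Theorem]
Suppose that $\bb{Z}$ is $n$-null. By Theorem A, every free abelian group is $n$-null, so Fact \ref{clfact} rules out $\mathfrak{d}=\aleph_m$ for $1\leq m\leq n$. As $\mathfrak{d}$ is uncountable, $\mathfrak{d}\geq\aleph_{n+1}$. If this holds for every $n$, then $\mathfrak{d}\geq\aleph_{\omega+1}$, because $\mathfrak{d}$ has uncountable cofinality.
\end{proof}

\begin{proof}[Proof of the Main Corollary]
The lower bounds on $2^{\aleph_0}$ follow from part (2) of the Main Theorem, since $\mathfrak{d}\leq 2^{\aleph_0}$. By part (1), they are attained by adding $\aleph_{n+1}$-many and $\aleph_{\omega+1}$-many Cohen reals, respectively, to a model of \textsf{GCH}. Lastly, if \textsf{CH} holds and $\chi\leq\aleph_n$, then $\Add(\omega,\chi)$ forces $2^{\aleph_0}\leq\aleph_n$. By part (2), it then forces $\Lim^k\A\neq 0$ for some $1\leq k\leq n$.
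\end{proof}

In the second of these models, $\Lim^n\A_{2^{\aleph_0}}=0$ for all $n>0$. The consistency of the case $n=2$ is another of the questions in \cite[\S 4]{ban2}.

\section{The case of Martin's Axiom}\label{martin}

The poset in the next proof is a higher-dimensional analogue of the usual poset for filling a gap. Unlike that poset, it always has the countable chain condition.

\begin{proposition}\label{ma}
Assume $\mathsf{MA}_\lambda$ for an infinite cardinal $\lambda$. If $\mc{X}=\langle X_s\mid s\in S\rangle$ is a family of subsets of a countable set and $|S|\leq\lambda$, then $\cH^n(\mc{X};\bb{Z})=0$ for all $n\geq 2$.
\end{proposition}

\begin{proof}
Fix an $n$-cocycle $c$. A condition is a pair $(u,b)$ such that $u\subseteq S$ is finite, $b\in C^{n-1}(\langle X_s\mid s\in u\rangle;\bb{Z})$, and $db$ is the restriction of $c$ to $u$. Conditions are ordered by extension.

We claim that $(u,b)$ and $(u',b')$ are compatible whenever $b$ and $b'$ agree on all tuples from $u\cap u'$. Fix a point $x$. Let $u_x=\{s\in u\mid x\in X_s\}$, and define $u'_x$ likewise. Let $\Sigma$ be the full simplex on $u_x\cup u'_x$, and let $L\subseteq\Sigma$ be the union of the full simplices on $u_x$ and on $u'_x$. Evaluation at $x$ turns $c$ into a simplicial $n$-cocycle $c_x$ on $\Sigma$. It turns $b\cup b'$ into an $(n-1)$-cochain $b_x$ on $L$ with $db_x=c_x\restriction L$.

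Choose $a_x$ on $\Sigma$ with $da_x=c_x$. The complex $L$ is empty, contractible, or a disjoint union of two simplices, so it has no cohomology in degree $n-1\geq 1$. Hence $b_x-a_x\restriction L=dw_x$ for some cochain $w_x$ on $L$. Extend $w_x$ arbitrarily to $\Sigma$. Then $a_x+dw_x$ extends $b_x$ and has coboundary $c_x$. For all but finitely many $x$, both $c_x$ and $b_x$ are zero, and we use the zero extension. Together these extensions define a condition with first coordinate $u\cup u'$ below both given conditions. This proves the claim.

For each finite $u$ there are only countably many possible $b$. The claim and the $\Delta$-system lemma therefore give the countable chain condition. Applied to the conditions $(\{s\},0)$, the claim also shows that $\{(u,b)\mid s\in u\}$ is dense for each $s\in S$. A filter meeting these dense sets yields a cochain whose coboundary is $c$.
\end{proof}

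Under $\mathsf{MA}_{\aleph_n}$ with $n\geq 2$, then, no subset of ${}^\omega\omega$ of cardinality $\aleph_n$ indexes a nontrivial $n$-coherent family in the sense of \cite[\S 2.3]{bhl}. This answers \cite[Question 7.5]{bhl} negatively.

\begin{proof}[Proof of Theorem B]
Enumerate $\mc{I}_\omega$ as $\langle X_\alpha\mid\alpha<2^{\aleph_0}\rangle$, and let $c$ be an $n$-cocycle, where $n\geq 3$. We define a cochain $b$ with $db=c$ by recursion on the largest index. Suppose that $b$ has been defined on tuples from $\gamma$ and satisfies $db=c$ there. For $\vec{\alpha}\in\gamma^n$, let
\[
t(\vec{\alpha})=b(\vec{\alpha})-c(\gamma,\vec{\alpha}).
\]
This defines an $(n-1)$-cochain for the family $\langle X_\alpha\cap X_\gamma\mid\alpha<\gamma\rangle$. It is a cocycle, since $dt(\vec{\alpha})=dc(\gamma,\vec{\alpha})=0$ for all $\vec{\alpha}\in\gamma^{n+1}$. As $n-1\geq 2$, Proposition \ref{ma} gives a $w$ with $dw=t$. Set $b(\gamma,\vec{\beta})=w(\vec{\beta})$ for $\vec{\beta}\in\gamma^{n-1}$, and extend by alternation. Then, for $\vec{\alpha}\in\gamma^n$,
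\[
db(\gamma,\vec{\alpha})=b(\vec{\alpha})-dw(\vec{\alpha})=c(\gamma,\vec{\alpha}),
\]
as required.
\end{proof}

\section{The case of arbitrary width}\label{width}

To prove Theorem C, we trivialize a cocycle in a further Cohen extension and then descend to the model we started from. The descent uses an analogue, for names, of the exactness of the Amitsur complex in commutative algebra.

Fix a poset $\bb{R}=\bb{P}_\Delta$, and write $G_0\times\dots\times G_p$ for the generic filter on $\bb{R}^{p+1}$. Names are identified when they are forced to be equal. If $\tau$ is an $\bb{R}^{p+1}$-name for an element of one of the groups considered below, let $\delta\tau$ be the $\bb{R}^{p+2}$-name for
\[
\sum_{i=0}^{p+1}(-1)^i\,\tau(G_0,\dots,\widehat{G_i},\dots,G_{p+1}).
\]

\begin{lemma}\label{descent}
Let $L$ be an abelian group and $\kappa$ an infinite cardinal.
\begin{enumerate}
\item The $\bb{R}^{p+1}$-names for elements of $\bigoplus_\kappa L^\omega$, as computed in the extension, form a complex under $\delta$ which is exact in all degrees $p\geq 1$.
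\item The $\bb{R}^{p+1}$-names for elements of $L$ form a complex which is exact in all degrees $p\geq 1$, and whose cohomology in degree $0$ is $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $p\geq 1$ and let $\tau$ be an $\bb{R}^{p+1}$-name with $\delta\tau=0$. By the countable chain condition, there is a countable $Z\subseteq\kappa$ such that $\tau$ is forced to vanish off $Z\times\omega$. Fix a maximal antichain deciding the finite set of columns on which $\tau$ is nonzero. For each $x\in Z\times\omega$, fix also a maximal antichain deciding $\tau(x)$. Any filter on $\bb{R}^{p+1}$ which meets all these antichains determines a value of $\tau$ in $\bigoplus_\kappa L^\omega$, whether or not it is generic.

These countably many antichains lie in $(\bb{P}_{\Delta_0})^{p+1}$ for some countable $\Delta_0\subseteq\Delta$. For each such antichain $A$ and each $s\in(\bb{P}_{\Delta_0})^p$, the set
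\[
\{r\in\bb{P}_{\Delta_0}\mid(r,s')\text{ extends a member of }A\text{ for some }s'\leq s\}
\]
is dense in $\bb{P}_{\Delta_0}$. Choose, in the ground model, a filter $g$ meeting these countably many dense sets. Then $g\times G_0\times\dots\times G_{p-1}$ is forced to meet all our antichains. So there is an $\bb{R}^p$-name $\sigma$ for $\tau(g,G_0,\dots,G_{p-1})$.

The identity $\delta\tau=0$ remains true when evaluated at $(g,G_0,\dots,G_p)$. Indeed, for each $x\in Z\times\omega$, a single condition in $g\times G_0\times\dots\times G_p$ decides the values at $x$ of all $p+2$ terms, and this condition forces their alternating sum to be zero. The identity so obtained says that $\tau=\delta\sigma$.

The complex in (2) is a direct summand of that in (1), so it is exact in positive degrees. In degree $0$, suppose that $\delta\tau=0$ and that $r$ and $r'$ force $\tau$ to equal $\ell$ and $\ell'$, respectively. Then $(r,r')$ forces $\ell=\ell'$. So $\tau$ is forced to equal a fixed element of $L$.
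\end{proof}

\begin{proof}[Proof of Theorem C]
Let $G$ be $\bb{P}_\chi$-generic over $V$, let $\kappa$ be an infinite cardinal, and let $\mc{I}$ be $\mc{I}_\kappa$ as computed in $V[G]$. By the remark following Lemma \ref{les}, it suffices to treat a divisible group $H\in V$. We prove the following statement by induction on $n\geq 1$:
\begin{equation*}
\cH^n(\mc{I};H)=0\text{ in every Cohen extension of }V[G].\tag{$*_n$}
\end{equation*}
Note that the family $\mc{I}$ stays fixed as the extension varies.

\begin{claim}\label{claimzero}
In every Cohen extension of $V[G]$, we have $\cH^0(\mc{I};H)=\bigoplus_\kappa H^\omega$.
\end{claim}

\begin{proof}
It is enough to show that every countably infinite column-finite $X\subseteq\kappa\times\omega$ in the extension has infinite intersection with a member of $\mc{I}$. Choose a countable $Z\subseteq\kappa$ in $V$ with $X\subseteq Z\times\omega$, and an injection of $\omega_2\times Z$ into $\chi$ in $V$. The associated sets $I(f_\alpha)$ lie in $V[G]$, and hence in $\mc{I}$. Now apply Lemma \ref{tall}.
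\end{proof}

Fix $n\geq 1$, and assume $(*_q)$ for $1\leq q<n$. Let $W=V[G^*]$ be a Cohen extension of $V[G]$, where $G^*\supseteq G$ is $\bb{P}_\Gamma$-generic over $V$ for some $\Gamma\supseteq\chi$. Let $c\in W$ be a cocycle in $C^n(\mc{I};H)$.

\begin{claim}\label{claimup}
For some set $\Delta$, the poset $\bb{P}_\Delta$ forces over $W$ that $c$ is a coboundary.
\end{claim}

\begin{proof}
Let $Z\in V$ be a nonempty subset of $\kappa$ with $|Z|<\chi$. Use an injection of $\omega_{n+1}\times Z$ into $\chi$, chosen in $V$, to define $\mc{C}_{n+1}$. This family refines $\mc{I}\cap(Z\times\omega)$. By Theorem \ref{cohen}, the part of $c$ on $Z\times\omega$ is therefore a coboundary in $W$.

By strong compactness \cite[\S 22]{kanamori}, there are an elementary embedding $j:V\to M$ with critical point $\chi$ and a set $Z^*\in M$ such that $j[\kappa]\subseteq Z^*\subseteq j(\kappa)$ and $|Z^*|^M<j(\chi)$. We have $j(\bb{P}_\Gamma)=\bb{P}_{j(\Gamma)}$, and $j$ maps $\bb{P}_\Gamma$ isomorphically onto $\bb{P}_{j[\Gamma]}$. Let $\Delta=j(\Gamma)\setminus j[\Gamma]$. Any $\bb{P}_\Delta$-generic filter over $W$ combines with $j[G^*]$ to give a $\bb{P}_{j(\Gamma)}$-generic filter $G'$ over $V$. In $V[G']$, the embedding then lifts to an elementary $j:W\to M[G']$.

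By elementarity and the first paragraph, $M[G']$ contains a cochain
\[
b^*\in C^{n-1}(j(\mc{I})\cap(Z^*\times\omega);j(H))
\]
whose coboundary is the part of $j(c)$ on $Z^*\times\omega$. The map $j\restriction H:H\to j(H)$ is an injective homomorphism in $V$. Since $H$ is divisible, there is a homomorphism $\rho:j(H)\to H$ with $\rho(j(h))=h$ for all $h\in H$. For $\vec{X}\in\mc{I}^n$ and $(\xi,k)\in\bigcap\vec{X}$, let
\[
b(\vec{X})(\xi,k)=\rho\big(b^*(j(\vec{X}))(j(\xi),k)\big).
\]
Then $b\in V[G']$ is alternating, and its values are finitely supported. For $\vec{X}\in\mc{I}^{n+1}$ and $(\xi,k)\in\bigcap\vec{X}$, we have
\[
db(\vec{X})(\xi,k)=\rho\big(j(c)(j(\vec{X}))(j(\xi),k)\big)=\rho\big(j(c(\vec{X})(\xi,k))\big)=c(\vec{X})(\xi,k).\qedhere
\]
\end{proof}

Now work in $W$, with $\bb{R}=\bb{P}_\Delta$. Let $D^{p,q}$ be the group of $\bb{R}^{p+1}$-names for elements of $C^q(\mc{I};H)$. With $\delta$ and the \v{C}ech differential $d$, these groups form a double complex. We check the hypotheses of Lemma \ref{edge}.

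A name for a cochain amounts to a family of names for its values on increasing tuples. Each row of $D$ is therefore a product of complexes as in Lemma \ref{descent}(2). So (a) holds, and $C$ is the complex $C^\bullet(\mc{I};H)$ of $W$. Each $\bb{R}^{p+1}$-extension of $W$ is a Cohen extension of $V[G]$, so (b) follows from the inductive hypothesis and the maximal principle.

By Claim \ref{claimzero}, $E$ is the complex of Lemma \ref{descent}(1) with $L=H$, so $\mc{H}^n(E)=0$. Hence $\mc{H}^n(C)\to\mc{H}^n(D^{0,\bullet})$ is injective. By Claim \ref{claimup} and the maximal principle, this map sends the class of $c$ to zero. Thus $c$ is a coboundary in $W$, which proves $(*_n)$. Taking $W=V[G]$ gives the theorem.
\end{proof}

\section{Conclusion}\label{conclusion}

Bannister \cite[Theorem 1.1]{ban2} proved that strong homology is additive and has compact supports on the locally compact metric spaces of weight at most $\kappa$ if and only if $\Lim^n\A_\kappa=0$ for all $n>0$. By the Main Corollary, the least value of the continuum compatible with this behavior for separable spaces is $\aleph_{\omega+1}$. By Theorem C, it is consistent relative to a strongly compact cardinal that this behavior holds for all locally compact metric spaces. We do not know whether a large cardinal is necessary here.

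\begin{question}
What is the consistency strength of the statement ``$\Lim^n\A_\kappa=0$ for all $n>0$ and all $\kappa$''?
\end{question}

The implication from $\mathfrak{d}=\aleph_n$ to $\Lim^n\A\neq 0$ holds for $n=1$ and, by Theorem B, is not provable for any $n\geq 3$. For $n=2$, the Main Theorem gives it under the additional assumption that $\Lim^1\A=0$.

\begin{question}
Does $\mathfrak{d}=\aleph_2$ imply that $\Lim^2\A\neq 0$?
\end{question}

Finally, our proof of Theorem A loses one degree for groups which are not free.

\begin{question}
If $\Lim^k\A=0$ for all $1\leq k\leq n$, must $\Lim^n\A[H]=0$ for every abelian group $H$?
\end{question}

\end{document}
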